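\documentclass[letterpaper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newlist{enumroman}{enumerate}{1}
\setlist[enumroman]{font=\normalfont,label=(\roman*),leftmargin=0.3in}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\kk{\Bbbk}
\def\ZZ{{}^{*}\mathbb Z}
\def\UU{\mathcal U}
\def\OO{\mathcal O}
\def\BB{\mathcal B}
\def\mm{\mathfrak m}
\def\EE{\mathcal E}
\def\uprod{{\textstyle\prod_{\UU}}\,}
\def\deg#1{|#1|}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Hom}{Hom}
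\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[The rank conjecture up to bounded index]{The rank conjecture for products of spheres\\ up to bounded index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57S17; secondary 16E45, 20D15, 55P62, 55T20}

\begin{abstract}
  A finite group acting freely on a product of \(k\) spheres is conjectured to have rank at most~\(k\).
  We prove this for solvable groups up to an index that depends only on~\(k\), and not on the dimensions of the spheres.
  In fact, the rank of the subgroup we find is at most the number~\(k_{o}\) of odd-dimensional spheres.

  The main step is to show that for large~\(m\) the group~\((\Z/m)^{r}\) can act freely only if \(r\le k_{o}\).
  The threshold for~\(m\) again depends only on~\(k\), and \(m\) may be a power of a small prime.
  The proof uses a version of the Eilenberg--Moore theorem for sequences of fibrations,
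  with coefficients in a field of characteristic~\(0\) in which the orders of the groups vanish.
  It also gives the analogous bound for rationally elliptic spaces, including homogeneous spaces.
\end{abstract}

\maketitle

\section{Introduction}

The rank of a finite group~\(G\) is the largest~\(r\) such that \(G\) contains \((\Z/p)^{r}\) for some prime~\(p\).
By a theorem of P.~A.~Smith, a group acting freely on a sphere has rank at most~\(1\).
The \emph{rank conjecture} predicts that a group acting freely on
\begin{equation}
  \label{eq:spheres}
  X = S^{n_{1}}\times\dots\times S^{n_{k}},
  \qquad n_{1},\dots,n_{k}\ge1,
\end{equation}
has rank at most~\(k\). At odd primes one even expects the bound~\(k_{o}\), the number of odd~\(n_{j}\), see~\cite[Sec.~1]{Hanke}.

The conjecture is known for two spheres (Heller~\cite{Heller}).
For spheres of equal dimension it was treated by Carlsson~\cite{Carlsson} and Adem--Browder~\cite{AdemBrowder},
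and for dimensions that are large compared to their differences by Okutan--Yal\c{c}\i n~\cite{OkutanYalcin}.
Hanke~\cite{Hanke} has shown that a free action of~\((\Z/p)^{r}\) forces \(r\le k_{o}\) if \(p>3\dim X\).
Recently VandeBogert~\cite{VandeBogert} has established the bound~\(r\le k\) for~\(p=2\).
He also announces joint work with Walker that gives \(p^{r}\le2^{k(p-1)}\) for all~\(p\).
For odd primes the conjecture is open.

The corresponding statement for a torus~\(T=(S^{1})^{r}\) is a classical application of rational homotopy theory~\cite{Halperin},~\cite{AlldayHalperin}.
The Eilenberg--Moore theorem recovers the cochains on~\(X\) from those on the Borel construction~\(X_{T}\) and on~\(BT\).
With rational coefficients all these cochain algebras can be made commutative.
One obtains a model for~\(X_{T}\) with few generators over~\(H^{*}(BT)\), and Krull's height theorem does the rest.

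For a finite group one needs coefficients that see its order, and then cochains are not commutative.
The Eilenberg--Moore map is still multiplicative in a strong sense:
Franz~\cite{Franz} has extended it to an \(A_{\infty}\)-quasi-isomorphism defined on the two-sided bar construction.
But an \(A_{\infty}\)-structure does not lead to a model with few generators.
Hanke restores commutativity in a range of degrees by inverting all primes that are small compared to~\(\dim X\).
This cannot be done if the dimension is unbounded, or if \(p\) itself is small.

In this paper we remove both restrictions, at the price of passing to a subgroup of bounded index.
All actions are cellular actions on finite-dimensional CW~complexes.
We call such a complex a \emph{cohomology product of \(k\)~spheres} if it has the same integral cohomology ring as a space~\eqref{eq:spheres}.
No assumption is made about the action on cohomology.

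\begin{theorem}
  \label{thm:main-1}
  For every~\(k\) there is a constant~\(C(k)\) with the following property:
  If a finite solvable group acts freely on a cohomology product of \(k\)~spheres, \(k_{o}\) of them of odd dimension,
  then it has a subgroup of index at most~\(C(k)\) and of rank at most~\(k_{o}\).
\end{theorem}

This applies to all \(p\)-groups and all groups of odd order.
The number~\(k_{o}\) is best possible because \((\Z/m)^{k_{o}}\) acts freely on~\eqref{eq:spheres} for every~\(m\).
Antipodal maps on even-dimensional spheres show that some passage to a subgroup is necessary.

Theorem~\ref{thm:main-1} follows by group theory from the next result, which is the heart of the paper.

\begin{theorem}
  \label{thm:main-2}
  For every~\(k\) there is a constant~\(m(k)\) with the following property:
  If \(m\ge m(k)\) and \((\Z/m)^{r}\) acts freely on a cohomology product of \(k\)~spheres,
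  \(k_{o}\) of them of odd dimension, then \(r\le k_{o}\).
\end{theorem}

For prime~\(m\) this is Hanke's theorem with a threshold that does not involve the dimensions.
The essential case for Theorem~\ref{thm:main-1} is that of a high power of a fixed prime, say \(m=3^{a}\).
Even for a single space~\eqref{eq:spheres} this case is not covered by~\cite{Hanke}.
In the language of Mundet i Riera~\cite{Mundet}, who asks for this number, the discrete degree of free symmetry of~\eqref{eq:spheres} equals~\(k_{o}\).

The argument is not limited to spheres.
A simply connected finite complex~\(X\) is rationally elliptic if \(\pi_{*}(X)\otimes\Q\) is finite-dimensional.

\begin{theorem}
  \label{thm:main-3}
  For every rationally elliptic complex~\(X\) there is a constant~\(m(X)\) with the following property:
  If \(m\ge m(X)\) and \((\Z/m)^{r}\) acts freely on a complex homotopy equivalent to~\(X\), then
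  \begin{equation*}
    r \le \dim\pi_{\mathrm{odd}}(X)\otimes\Q - \dim\pi_{\mathrm{even}}(X)\otimes\Q.
  \end{equation*}
\end{theorem}

For large primes such a bound was suggested in~\cite[Sec.~1]{Hanke}.
It is sharp for homogeneous spaces, see Corollary~\ref{thm:homogeneous}.

Here is the idea of the proof. Let \(q\) be a high power of~\(p\).
The failure of integral cochains to be commutative is, in each arity, a matter of torsion of bounded order.
The classes in~\(H^{*}(B\Z/q)\) that we want to keep have order~\(q\).
We would therefore like to invert every fixed integer and at the same time to set \(q=0\).
This is possible along a sequence of counterexamples with~\(q\to\infty\), by means of an ultraproduct.
The limiting cochain algebras are commutative and defined over a field of characteristic~\(0\).
They are graded by non-standard integers, which absorbs the dimensions of the spheres.

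Three difficulties arise.
The bar construction does not commute with the limit, so that the Eilenberg--Moore theorem has to be proved again.
The limit of~\(BG\) has to be mapped to the polynomial part of its cohomology.
Finally, this polynomial part is not Noetherian, and Krull's theorem does not apply to it.
We instead solve our equations over the \(p\)-adic numbers and then show that the solutions stay bounded.

The use of ultraproducts to reach characteristic~\(0\) is familiar from Ax--Kochen~\cite{AxKochen}
and, in homotopy theory, from Barthel--Schlank--Stapleton~\cite{BarthelEtAl}.
Our treatment of~\(BG\) is a variant of Sullivan's proof of formality from a grading automorphism~\cite[Sec.~12]{Sullivan}, compare also~\cite{CiriciHorel}.
The equations come from Halperin's pure model~\cite{Halperin}, as they do in~\cite{Hanke}.

We do not prove the rank conjecture itself.
For elementary abelian \(p\)-groups with~\(p<m(k)\) our results say nothing new,
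and the proof gives no explicit values for the constants. See Remark~\ref{rem:small-p}.

Section~\ref{sec:prelim} contains algebraic background, and limits of cochain algebras are introduced in Section~\ref{sec:limits}.
The Eilenberg--Moore theorem for them appears in Section~\ref{sec:e-m} and is used in Section~\ref{sec:model} to build a model for the Borel construction.
Theorems~\ref{thm:main-2} and~\ref{thm:main-3} are proved in Section~\ref{sec:homocyclic}, and Theorem~\ref{thm:main-1} in Section~\ref{sec:solvable}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Generalities}

We write \(C_{*}(-)\),~\(C^{*}(-)\) and~\(H^{*}(-)\) for normalized singular chains, cochains and cohomology,
with integer coefficients unless indicated otherwise. Base points induce augmentations.
The Borel construction of a \(G\)-space~\(X\) is \(X_{G}=EG\times_{G}X\).
If the finite group~\(G\) acts freely, then \(X_{G}\simeq X/G\), so that
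\begin{equation}
  \label{eq:vanishing}
  H^{n}(X_{G})=0 \qquad\text{for \(n>\dim X\).}
\end{equation}

We fix a non-principal ultrafilter~\(\UU\) on the natural numbers.
``For almost all~\(i\)'' means for all~\(i\) in some member of~\(\UU\).
The ultraproduct of a sequence of sets~\(M_{i}\) is denoted by~\(\uprod M_{i}\), and the class of a sequence~\((x_{i})\) by~\([x_{i}]\).
Ultraproducts of abelian groups are exact and commute with finite direct sums.

\subsection{Non-standard degrees}

Let \(\ZZ=\uprod\Z\). This is a domain in which every finitely generated ideal is principal. Hence torsion-free \(\ZZ\)-modules are flat.
When using its additive group for degrees, we call it~\(\Gamma\).
It is totally ordered and has a parity map~\(\Gamma\to\Z/2\). Its smallest positive element is~\(1\), and the subgroup~\(\Z\subset\Gamma\) is convex.

From now on complexes, dgas and commutative dgas (cdgas) over~\(\ZZ\) or over a field are \(\Gamma\)-graded,
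with differentials of degree~\(1\) and with signs given by the parity.
Such a complex is a direct sum of ordinary unbounded complexes, one for each coset of~\(\Z\) in~\(\Gamma\).
Those parts of differential homological algebra that hold for unbounded complexes~\cite{Hinich} carry over with the same proofs.
We use semifree resolutions and derived tensor products.
In characteristic~\(0\) we also use the lifting lemma for Sullivan algebras,
and the factorization of a cdga map~\(R\to A\) into a cdga map~\(R\to\tilde A\), with \(\tilde A\) semifree over~\(R\), and a quasi-isomorphism~\(\tilde A\to A\).
Induction on the degree is not available. Lemma~\ref{thm:nakayama} will replace it.

A dg~module over a dga~\(R\) is called \emph{finite} if it is quasi-isomorphic to a semifree module with a finite basis.
The finite modules form the triangulated subcategory generated by the shifts of~\(R\) by elements of~\(\Gamma\).

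\subsection{Commutative replacements}
\label{sec:rectify}

Let \(\EE\) be the Barratt--Eccles operad. It is an \(E_{\infty}\)-operad acting naturally on~\(C^{*}(X)\),
and it contains the associative operad, which acts via the cup product~\cite{BergerFresse}.

Over a field~\(\kk\) of characteristic~\(0\), augmented \(\EE\)-algebras can be replaced by augmented cdgas in a functorial way.
We recall the construction from~\cite[Part~II]{KrizMay} in order to see that the grading plays no role.
Let \(\mathbf E\) and~\(\mathbf C\) be the monads for non-unital \(\EE\)-algebras and non-unital commutative algebras.
Since coinvariants under finite groups are exact over~\(\kk\), both monads preserve quasi-isomorphisms,
and \(\mathbf EV\to\mathbf CV\) is a quasi-isomorphism for any complex~\(V\).
If \(I\) is the augmentation ideal of an \(\EE\)-algebra, then the monadic bar construction therefore gives natural quasi-isomorphisms of non-unital \(\EE\)-algebras
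\begin{equation}
  \label{eq:rectify}
  I \longleftarrow B(\mathbf E,\mathbf E,I) \longrightarrow B(\mathbf C,\mathbf E,I).
\end{equation}
The \emph{commutative replacement} of~\(\kk\oplus I\) is the cdga~\(\kk\oplus B(\mathbf C,\mathbf E,I)\).
The replacement of~\(\kk\) is~\(\kk\), and that of a cdga maps to this cdga by a quasi-isomorphism.

\subsection{Elliptic models}
\label{sec:elliptic}

Let \((\Lambda W,d)\) be a cdga over~\(\kk\) that is free on finitely many generators~\(w_{1}\),~\dots,~\(w_{l}\) such that
\begin{equation}
  0<\deg{w_{1}}\le\dots\le\deg{w_{l}}
  \qquad\text{and}\qquad
  dw_{j}\in\Lambda(w_{1},\dots,w_{j-1}).
\end{equation}
We denote the odd generators by~\(y_{1}\),~\dots,~\(y_{a}\) and the even ones by~\(e_{1}\),~\dots,~\(e_{b}\).
Let \(\bar f_{j}\in\kk[e]=\kk[e_{1},\dots,e_{b}]\) be obtained from~\(dy_{j}\) by setting all odd generators equal to~\(0\).
We say that \(\Lambda W\) is \emph{elliptic of type~\((a,b)\)} if
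\begin{equation}
  \label{eq:elliptic}
  \dim_{\kk}\kk[e]/(\bar f_{1},\dots,\bar f_{a})<\infty.
\end{equation}
An \emph{elliptic model} for a cdga~\(F\) is a quasi-isomorphism from such an algebra to~\(F\).
By the lifting lemma, its existence depends only on the quasi-isomorphism type of~\(F\).
The minimal model of a rationally elliptic complex is elliptic in this sense,
with \(a\) and~\(b\) the dimensions of the odd and the even rational homotopy~\cite[Prop.~32.4]{FHT}.

\section{Limits of cochain algebras}
\label{sec:limits}

\subsection{The coefficient field}

Let \((q_{i})\) be a sequence of prime powers tending to infinity, and let \(p_{i}\) be the prime dividing~\(q_{i}\).
The sequence~\((p_{i})\) may be constant.
Let \(K_{i}\) be an algebraic closure of the \(p_{i}\)-adic numbers and \(\OO_{i}\) its valuation ring.
Then \(K=\uprod K_{i}\) is an algebraically closed field, and \(\OO=\uprod\OO_{i}\) is a valuation ring of~\(K\) containing~\(\ZZ\).

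We call \(x\in K\) \emph{bounded} if \(cx\in\OO\) for some ordinary integer~\(c>0\).
The bounded elements form a ring~\(\BB\). Since it contains~\(\OO\), it is a valuation ring of~\(K\).
Its maximal ideal~\(\mm\) consists of~\(0\) and the inverses of the unbounded elements. We set
\begin{equation}
  \kk=\BB/\mm.
\end{equation}
This is a \(\ZZ\)-algebra, and a field of characteristic~\(0\) because \(\Q\subset\BB\).
On the other hand, an ordinary integer~\(c>0\) is divisible by~\(q_{i}\) only for finitely many~\(i\).
Hence the inverse of~\(q=[q_{i}]\) is unbounded, and
\begin{equation}
  \label{eq:q-zero}
  q=0 \quad\text{in \(\kk\).}
\end{equation}

\subsection{The limit}

For a sequence of ordinary cochain complexes~\(C_{i}\) of abelian groups, let \(\uprod C_{i}\) be the \(\Gamma\)-graded complex
whose component of degree~\([n_{i}]\) is~\(\uprod C_{i}^{n_{i}}\). We define
\begin{equation}
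  \Lim C_{i} = \bigl(\uprod C_{i}\bigr)\otimes_{\ZZ}\kk.
\end{equation}
Multilinear operations on the~\(C_{i}\) induce such operations on the limit.
Thus for pointed spaces~\(X_{i}\) the limit~\(\Lim C^{*}(X_{i})\) is an augmented \(\EE\)-algebra over~\(\kk\).
We write \(\mathcal A(X_{\bullet})\) for its commutative replacement.

If the~\(C_{i}\) are torsion-free, then \(\uprod C_{i}\) and all its submodules are flat.
The universal coefficient theorem has two consequences.
First, tensoring with~\(\kk\) preserves quasi-isomorphisms between torsion-free complexes over~\(\ZZ\).
Second,
\begin{equation}
  \label{eq:uct}
  H^{*}(\Lim C_{i})=\Lim H^{*}(C_{i})
\end{equation}
if the torsion in~\(H^{*}(C_{i})\) is annihilated by a positive integer independent of~\(i\).
Indeed, in this case \(\bigl(\uprod H^{*}(C_{i})\bigr)\otimes\Q\) is flat.

\begin{lemma}
  \label{thm:models}
  \hfill
  \begin{enumroman}
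  \item
    \label{thm:models-1}
    If each~\(X_{i}\) is a cohomology product of \(k\)~spheres, \(k_{o}\) of them of odd dimension,
    then \(\mathcal A(X_{\bullet})\) has an elliptic model of type~\((k,k-k_{o})\).
  \item
    \label{thm:models-2}
    If each~\(X_{i}\) is homotopy equivalent to a fixed rationally elliptic complex~\(X\),
    then the minimal model of~\(X\), tensored with~\(\kk\), is an elliptic model for~\(\mathcal A(X_{\bullet})\).
  \end{enumroman}
\end{lemma}

\begin{proof}
  \ref{thm:models-1}:
  By~\eqref{eq:uct}, the cohomology of~\(\mathcal A(X_{\bullet})\) is a tensor product of \(k\)~algebras~\(\kk[x]/(x^{2})\)
  on generators of positive degree in~\(\Gamma\), and \(k_{o}\) of these degrees are odd.
  For each odd~\(x\) we take a closed generator~\(y\). For each even~\(x\) we take a closed generator~\(e\) and a generator~\(y\) with~\(dy=e^{2}\).
  Choosing cocycles representing the classes~\(x\), and cochains bounding the squares of the even ones, gives a quasi-isomorphism.
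  Condition~\eqref{eq:elliptic} is clear.

  \ref{thm:models-2}:
  We may assume \(X_{i}=X\). By~\eqref{eq:uct}, the diagonal~\(C^{*}(X)\otimes\kk\to\Lim C^{*}(X)\) is a quasi-isomorphism of \(\EE\)-algebras.
  So is \(C^{*}(X)\otimes\Q\to C^{*}(X;\Q)\), and so are the maps
  \begin{equation}
    C^{*}(X;\Q)\to(C_{PL}\otimes A_{PL})(X)\leftarrow A_{PL}(X)
  \end{equation}
  from~\cite[Thm.~10.9]{FHT}, because the tensor product of an \(\EE\)-algebra with a cdga is an \(\EE\)-algebra.
  Taking commutative replacements connects \(\mathcal A(X_{\bullet})\) with~\(A_{PL}(X)\otimes\kk\) by quasi-isomorphisms of cdgas.
\end{proof}

\section{The Eilenberg--Moore theorem in the limit}
\label{sec:e-m}

Let finite groups~\(G_{i}\) act on spaces~\(X_{i}\). We choose base points in~\(X_{i}\) and in~\(EG_{i}\).
The Borel fibrations~\(X_{i}\to(X_{i})_{G_{i}}\to BG_{i}\) then lead to maps of augmented cdgas
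\begin{equation}
  \label{eq:RAF}
  R=\mathcal A(BG_{\bullet}) \longrightarrow A=\mathcal A\bigl((X_{\bullet})_{G_{\bullet}}\bigr) \longrightarrow F=\mathcal A(X_{\bullet})
\end{equation}
whose composition factors through~\(\kk\).

The two-sided bar construction of the triple~\((\kk,R,A)\) only contains words of ordinary finite length,
unlike the limit of the individual bar constructions.
The following result is therefore not a formal consequence of the usual Eilenberg--Moore theorem.
It needs a uniform bound on the fibres.

\begin{proposition}
  \label{thm:e-m}
  Assume that \(G_{i}\) acts trivially on~\(H^{*}(X_{i})\),
  and that this abelian group is generated by a number of homogeneous elements that is bounded independently of~\(i\).
  Then \(A\) is a finite \(R\)-module, and the canonical map
  \begin{equation*}
    \kk\otimes^{L}_{R}A\to F
  \end{equation*}
  is a quasi-isomorphism.
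\end{proposition}

\begin{proof}
  By the naturality of~\eqref{eq:rectify}, we may work with the dgas~\(\Lim C^{*}(-)\) instead of their commutative replacements.
  We begin over~\(\ZZ\) and write \(\hat R\),~\(\hat A\) and~\(\hat F\) for the ultraproducts of the three sequences of cochain algebras.

  Let \(N=(N_{i})\) be a sequence where each~\(N_{i}\) is a bounded below cochain complex of \(\Z G_{i}\)-modules. The cup product makes
  \begin{equation}
    \Phi(N)=\uprod\Hom_{G_{i}}\bigl(C_{*}(EG_{i}),N_{i}\bigr)
  \end{equation}
  a dg~module over~\(\Phi(\Z)=\hat R\). Evaluation at the base points of the spaces~\(EG_{i}\) gives a natural map
  \begin{equation}
    \label{eq:em-map}
    \ZZ\otimes^{L}_{\hat R}\Phi(N)\to\uprod N_{i}.
  \end{equation}
  Let us call \(N\) \emph{good} if \(\Phi(N)\) is finite and \eqref{eq:em-map} a quasi-isomorphism.

  The functor~\(\Phi\) is exact and preserves quasi-isomorphisms.
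  Goodness is therefore invariant under quasi-isomorphisms, and if two terms of a short exact sequence are good, then so is the third.
  Goodness is also preserved if each~\(N_{i}\) is shifted by some integer~\(n_{i}\), since this shifts both sides of~\eqref{eq:em-map} by~\([n_{i}]\).
  The constant sequence~\(\Z\) is good.
  By taking free resolutions over~\(\Z\), we see that any sequence of trivial modules with a bounded number of generators is good,
  in whatever degrees the modules are placed.

  The complexes~\(C^{*}(X_{i})\) have cohomology in a bounded number of degrees.
  Truncating at these degrees, we build them up to quasi-isomorphism from a bounded number of such sequences.
  Hence \(N=(C^{*}(X_{i}))\) is good.

  The shuffle map~\(C_{*}(EG_{i})\otimes C_{*}(X_{i})\to C_{*}(EG_{i}\times X_{i})\) is an equivariant homotopy equivalence
  and a morphism of coalgebras~\cite[Sec.~17]{EilenbergMoore}.
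  Its transpose gives a quasi-isomorphism of \(\hat R\)-modules~\(\hat A\to\Phi(N)\) that is compatible with the maps to~\(\hat F\).
  Thus there is a semifree \(\hat R\)-module~\(M\) with a finite basis and a quasi-isomorphism~\(M\to\hat A\)
  such that \(\ZZ\otimes_{\hat R}M\to\hat F\) is a quasi-isomorphism as well.
  All four complexes are torsion-free, so that both maps remain quasi-isomorphisms after tensoring with~\(\kk\).
\end{proof}

\section{A model for the Borel construction}
\label{sec:model}

In this section \(G_{i}=(\Z/q_{i})^{r}\) for a fixed integer~\(r\ge0\). We keep the notation from~\eqref{eq:RAF}.

\subsection{The classifying space}

Let \(s_{1}\),~\dots,~\(s_{r}\in H^{1}(BG_{i};\Z/q_{i})\) be the coordinate homomorphisms
and \(t_{1}\),~\dots,~\(t_{r}\in H^{2}(BG_{i})\) their integral Bocksteins.
Then \(H^{*}(BG_{i};\Z/q_{i})\) is free over~\((\Z/q_{i})[t_{1},\dots,t_{r}]\) on the products~\(s_{I}\) with \(I\subset\{1,\dots,r\}\).

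The ring~\(\Z/q_{i}\) is self-injective.
Hence \(C^{*}(BG_{i};\Z/q_{i})\) is a bounded below complex of injective modules with injective cohomology,
and as such it is homotopy equivalent to its cohomology.
By~\eqref{eq:q-zero} we have \(\Lim C^{*}(BG_{i})=\Lim C^{*}(BG_{i};\Z/q_{i})\). Therefore
\begin{equation}
  \label{eq:HR}
  H^{*}(R)=\Lim H^{*}(BG_{i};\Z/q_{i})=\bigoplus_{I}S\,s_{I}
  \qquad\text{where}\qquad
  S=\Lim\Z[t_{1},\dots,t_{r}].
\end{equation}
We consider the subalgebra~\(S\) as a cdga with trivial differential.
It is concentrated in even non-negative degrees, and \(S^{0}=\kk\). We write \(S^{+}\) for the augmentation ideal.
Note that \(S\) contains polynomials of non-standard degree, for instance \(t_{j}^{n}\) for all~\(0\le n\in\Gamma\).

\begin{proposition}
  \label{thm:R-S}
  There are morphisms of augmented cdgas
  \begin{equation*}
    R \longleftarrow R' \longrightarrow S
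  \end{equation*}
  such that the first is a quasi-isomorphism and the induced map~\(H^{*}(R)\to S\) is the identity on~\(S\).
\end{proposition}

\begin{proof}
  Choose \(\lambda\in\{2,3\}\) different from~\(p_{i}\) for almost all~\(i\).
  For any~\(n\in\Gamma\), the power~\(\lambda^{n}\) is a unit in~\(\OO\), hence non-zero in~\(\kk\).
  Multiplication by~\(\lambda\) on the groups~\(G_{i}\) induces an endomorphism~\(\psi\) of the augmented cdga~\(R\).
  It multiplies each~\(s_{j}\) and each~\(t_{j}\) by~\(\lambda\).
  So \(H^{*}(R)\) is the direct sum of the subspaces
  \begin{equation}
    H_{n}=\bigoplus_{I}S^{2(n-|I|)}\,s_{I},
    \qquad 0\le n\in\Gamma,
  \end{equation}
  and \(\psi\) acts on~\(H_{n}\) by~\(\lambda^{n}\).
  The space~\(H_{n}\) lives in degrees \(2n-r\) through~\(2n\), and its component of degree~\(2n\) is~\(S^{2n}\).

  For~\(n>0\) let \(R_{(n)}\) be the part of the augmentation ideal of~\(R\) with degrees in~\(2n+\Z\).
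  Its cohomology is the sum of the~\(H_{n+j}\) with~\(j\in\Z\) and~\(n+j>0\).
  Let \(x\) be a variable of degree~\(0\), and let \(\Omega=\Lambda(u,du)\) be the polynomial forms on the interval.
  For~\(\omega\in R_{(n)}[x]\otimes\Omega\) we write \(\omega_{0}\),~\(\omega_{1}\in R_{(n)}[x]\) for the values at the two endpoints.
  Let \(P_{n}\) be the kernel of the chain map
  \begin{equation}
    \label{eq:difference}
    R_{(n)}[x]\otimes\Omega\to R_{(n)}[x],
    \qquad
    \omega\mapsto\psi\,\omega_{0}(x)-\lambda^{n}\,\omega_{1}(x+1).
  \end{equation}
  This map is surjective, for it sends \(-\lambda^{-n}\,u\,c(x-1)\) to~\(c(x)\).
  In cohomology it acts on~\(H_{n+j}[x]\) by
  \begin{equation}
    c(x)\mapsto\lambda^{n}\bigl(\lambda^{j}c(x)-c(x+1)\bigr).
  \end{equation}
  Since \(\kk\) has characteristic~\(0\), this is bijective for~\(j\ne0\), and for~\(j=0\) it is surjective with kernel~\(H_{n}\).
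  Hence the map~\(P_{n}\to R\), \(\omega\mapsto\omega_{0}(0)\) identifies \(H^{*}(P_{n})\) with~\(H_{n}\).

  Let \(R'_{n}\subset P_{n}\) be spanned by all elements of degree~\(<2n\) and the cocycles of degree~\(2n\).
  This inclusion is a quasi-isomorphism.
  Both terms in~\eqref{eq:difference} are multiplicative, so that \(P_{n}P_{n'}\subset P_{n+n'}\) and also \(R'_{n}R'_{n'}\subset R'_{n+n'}\).
  Thus the external direct sum
  \begin{equation}
    R'=\kk\oplus\bigoplus_{n>0}R'_{n}
  \end{equation}
  is an augmented cdga, and \(\omega\mapsto\omega_{0}(0)\) defines a quasi-isomorphism~\(R'\to R\).
  The morphism~\(R'\to S\) sends a cocycle of degree~\(2n\) in~\(R'_{n}\) to its class in~\(S^{2n}\) and the elements of lower degree in~\(R'_{n}\) to~\(0\).
\end{proof}

\subsection{Lifting the model of the fibre}

For a dg~\(S\)-module~\(M\) we write \(\bar M=\kk\otimes_{S}M\).
We say that \(M\) is \emph{well-founded} if it is homotopy equivalent to a dg~module which is free over~\(S\)
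on a basis whose degrees form a well-ordered subset of~\(\Gamma\).
The mapping cone of a map between well-founded modules is again well-founded.

\begin{lemma}
  \label{thm:nakayama}
  Let \(M\) be well-founded.
  \begin{enumroman}
  \item
    \label{thm:nakayama-1}
    If \(H^{*}(\bar M)\) vanishes in degrees~\(<n\), then \(H^{n}(M)\to H^{n}(\bar M)\) is surjective.
  \item
    \label{thm:nakayama-2}
    If \(\bar M\) is acyclic, then so is~\(M\).
  \end{enumroman}
\end{lemma}

\begin{proof}
  We may assume \(M=S\otimes V\) where the set of degrees of~\(V\) is well-ordered.
  Write the differential as~\(1\otimes d_{V}+\delta\) with~\(\delta(V)\subset S^{+}\otimes V\).
  Because \(S^{+}\) starts in degree~\(2\), the map~\(\delta\) strictly lowers the degree in~\(V\).
  Choose a contraction of~\((V,d_{V})=\bar M\) onto its cohomology. Its homotopy~\(h\) also lowers the degree in~\(V\).
  As there are no infinite descending sequences of such degrees, \((1\otimes h)\,\delta\) is locally nilpotent.

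  The perturbation lemma now gives an \(S\)-linear homotopy equivalence between~\(M\) and~\(S\otimes H^{*}(\bar M)\),
  where the latter has a differential with values in~\(S^{+}\otimes H^{*}(\bar M)\).
  This proves~\ref{thm:nakayama-2}. Under the assumption of~\ref{thm:nakayama-1}, \(S^{+}\otimes H^{*}(\bar M)\) vanishes in degree~\(n+1\),
  so that \(1\otimes H^{n}(\bar M)\) consists of cocycles.
\end{proof}

\begin{proposition}
  \label{thm:borel-model}
  In the situation of Proposition~\ref{thm:e-m}, assume that each~\(G_{i}\) acts freely on the finite-dimensional complex~\(X_{i}\)
  and that \(F\) has an elliptic model~\((\Lambda W,d)\).
  Then there is an \(S\)-linear cdga differential~\(D\) on~\(S\otimes\Lambda W\), congruent to~\(d\) modulo~\(S^{+}\),
  and a positive~\(N\in\Gamma\) such that \(t_{1}^{N}\),~\dots,~\(t_{r}^{N}\) are coboundaries for~\(D\).
\end{proposition}

\begin{proof}
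  Factor the map~\(R'\to R\to A\) through a quasi-isomorphism of cdgas~\(\tilde A\to A\) with \(\tilde A\) semifree over~\(R'\), and set
  \begin{equation}
    B=S\otimes_{R'}\tilde A.
  \end{equation}
  This is a cdga over~\(S\).
  By Proposition~\ref{thm:e-m}, \(\tilde A\) is homotopy equivalent to a semifree \(R'\)-module with a finite basis. Hence \(B\) is well-founded.
  By the same result, \(\bar B=\kk\otimes_{R'}\tilde A\to F\) is a quasi-isomorphism of cdgas.
  We therefore get a quasi-isomorphism~\(\varphi\colon\Lambda W\to\bar B\).

  Let \(N=[N_{i}]\) with~\(2N_{i}>\dim X_{i}\). By~\eqref{eq:vanishing}, the class~\(t_{j}^{N}\in H^{*}(R')\) maps to~\(0\) in~\(H^{*}(\tilde A)\).
  Any cocycle in~\(R'\) representing it maps to~\(t_{j}^{N}\in S\). Thus \(t_{j}^{N}\) is a coboundary in~\(B\).
  It remains to find \(D\) and a quasi-isomorphism~\(S\otimes\Lambda W\to B\) of cdgas over~\(S\).

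  Write \(\Lambda_{j}=\Lambda(w_{1},\dots,w_{j})\).
  Assume that we have defined \(D\) on~\(S\otimes\Lambda_{j}\) together with a map~\(\varphi_{j}\colon S\otimes\Lambda_{j}\to B\) of cdgas over~\(S\),
  reducing to~\(d\) and~\(\varphi\) modulo~\(S^{+}\). For~\(j=0\) there is nothing to do.
  By Dickson's lemma, a submonoid of~\(\Gamma\) generated by finitely many positive elements is well-ordered.
  So \(S\otimes\Lambda_{j}\) is well-founded, and so is the mapping cone~\(M_{j}\) of~\(\varphi_{j}\).
  Its reduction~\(\bar M_{j}\) is quasi-isomorphic to the quotient complex~\(\Lambda W/\Lambda_{j}\).

  Let \(j<l\), \(w=w_{j+1}\) and~\(n=\deg{w}\). Then \(\Lambda W/\Lambda_{j}\) vanishes in degrees~\(<n\).
  A cocycle of degree~\(n\) in~\(M_{j}\) is, up to sign, a pair~\((z,c)\) where \(z\in S\otimes\Lambda_{j}\) is a cocycle of degree~\(n+1\)
  and \(c\in B\) satisfies \(dc=\varphi_{j}(z)\).
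  In the same way, \((dw,\varphi(w))\) is a cocycle in~\(\bar M_{j}\).
  By Lemma~\ref{thm:nakayama}\,\ref{thm:nakayama-1} its class lifts to~\(M_{j}\).
  Since \(M_{j}\to\bar M_{j}\) is surjective, the cocycle itself lifts to some cocycle~\((z,c)\).
  Setting \(Dw=z\) and~\(\varphi_{j+1}(w)=c\) completes the inductive step.

  For~\(j=l\) the complex~\(\bar M_{l}\) is acyclic. By Lemma~\ref{thm:nakayama}\,\ref{thm:nakayama-2}, \(\varphi_{l}\) is a quasi-isomorphism.
\end{proof}

\section{Free actions of \texorpdfstring{\((\Z/m)^{r}\)}{homocyclic groups}}
\label{sec:homocyclic}

\subsection{Bounded solutions}

A \emph{bounded form} of degree~\(n=[n_{i}]\) is given by a sequence of homogeneous polynomials~\(g_{i}\in K_{i}[t_{1},\dots,t_{r}]\)
of polynomial degree~\(n_{i}\) such that for some ordinary integer~\(c>0\) almost all~\(c\,g_{i}\) have coefficients in~\(\OO_{i}\).
Its value at a point~\(\alpha\in\OO^{r}\) lies in~\(\BB\).

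Evaluating integer polynomials at~\(\alpha\in\OO^{r}\) and reducing modulo~\(\mm\) defines a homomorphism of ungraded \(\kk\)-algebras
\begin{equation}
  \operatorname{ev}_{\alpha}\colon S\to\kk.
\end{equation}
An element~\(g\in S^{2n}\) is a finite \(\kk\)-linear combination of sequences of integer polynomials.
By lifting the coefficients of this combination to~\(\BB\) we get a bounded form~\(\tilde g\) of degree~\(n\), which we call a \emph{lift} of~\(g\).
The residue of~\(\tilde g(\alpha)\) is~\(\operatorname{ev}_{\alpha}(g)\).

\begin{proposition}
  \label{thm:krull}
  Let \(e_{1}\),~\dots,~\(e_{b}\) be variables of positive even degrees in~\(\Gamma\),
  and let \(f_{1}\),~\dots,~\(f_{a}\in S[e]\) be homogeneous of positive degree.
  Assume that their reductions~\(\bar f_{j}\in\kk[e]\) modulo~\(S^{+}\) satisfy~\eqref{eq:elliptic}.
  If the ideal~\((f_{1},\dots,f_{a})\) contains \(t_{1}^{N}\),~\dots,~\(t_{r}^{N}\) for some positive~\(N\in\Gamma\), then \(r\le a-b\).
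\end{proposition}

\begin{proof}
  Assume \(r+b>a\).
  Each~\(f_{j}\) involves finitely many monomials~\(e^{\mu}\) with ordinary exponents.
  Lifting their coefficients gives \(\tilde f_{j}\), represented by a sequence of polynomials in~\(K_{i}[t,e]\).
  Let \(\deg{e_{v}}=[2d_{v,i}]\). For almost all~\(i\) these polynomials are homogeneous of positive weight
  if the variables~\(t_{1}\),~\dots,~\(t_{r}\) have weight~\(1\) and \(e_{v}\) has weight~\(d_{v,i}\).
  In particular, they vanish at the origin.

  There are fewer equations than variables, so that by Krull's height theorem they have a common zero~\((\alpha_{i},\beta_{i})\ne0\) in~\(K_{i}^{r}\times K_{i}^{b}\).
  By homogeneity we can arrange that either \(\alpha_{i}=0\), or \(\alpha_{i}\in\OO_{i}^{r}\) and one of its coordinates is a unit.
  We obtain a common zero~\((\alpha,\beta)\ne0\) of the~\(\tilde f_{j}\) in~\(\OO^{r}\times K^{b}\),
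  where either \(\alpha=0\) or some coordinate of~\(\alpha\) is a unit in~\(\OO\).

  We claim that \(\alpha\ne0\) and~\(\beta\in\BB^{b}\). This is clear for~\(\beta=0\), so let \(\beta\ne0\).
  By~\eqref{eq:elliptic} there is an ordinary integer~\(L>0\) such that
  \begin{equation}
    e_{v}^{L}=\sum_{j}h_{vj}\,\bar f_{j}
  \end{equation}
  for~\(1\le v\le b\) and certain homogeneous~\(h_{vj}\in\kk[e]\).
  We lift the coefficients of the~\(h_{vj}\) to~\(\BB\) and evaluate \(\sum_{j}\tilde h_{vj}\tilde f_{j}\) at~\((\alpha,\beta)\). This gives identities
  \begin{equation}
    \label{eq:integral}
    \beta_{v}^{L}=\sum_{\mu}\varepsilon_{v\mu}\,\beta^{\mu}+\sum_{\nu}g_{v\nu}(\alpha)\,\beta^{\nu}.
  \end{equation}
  Both sums are finite, \(\varepsilon_{v\mu}\in\mm\), the~\(g_{v\nu}\) are bounded forms of positive degree, and
  \begin{equation}
    \label{eq:weights}
    \deg{e^{\mu}}=L\,\deg{e_{v}},
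    \qquad
    \deg{e^{\nu}}<L\,\deg{e_{v}}
  \end{equation}
  for all exponents that occur.

  These are finitely many linear conditions on the degrees~\(\deg{e_{v}}\) with ordinary integer coefficients.
  They hold for the integers~\(d_{v,i}\) for almost all~\(i\).
  By picking one such~\(i\) we find \emph{ordinary} positive integers~\(d_{1}\),~\dots,~\(d_{b}\) with
  \begin{equation}
    \mu\cdot d=L\,d_{v},
    \qquad
    \nu\cdot d<L\,d_{v}
  \end{equation}
  for the exponents in~\eqref{eq:weights}.

  Choose \(\rho_{v}\in K\) with~\(\rho_{v}^{d_{v}}=\beta_{v}\) for each~\(v\).
  Since \(\OO\) is a valuation ring, one of these elements, say \(\rho=\rho_{v}\ne0\), divides all the others.
  Then \(\beta^{\mu}\in\rho^{\mu\cdot d}\OO\) for every~\(\mu\).
  Dividing \eqref{eq:integral} for this~\(v\) by~\(\rho^{Ld_{v}}\) shows
  \begin{equation}
    1\in\mm+\sum_{\nu}g_{v\nu}(\alpha)\,\rho^{-(Ld_{v}-\nu\cdot d)}\,\OO.
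  \end{equation}
  If \(\alpha=0\), then the sum vanishes. If \(\rho\) is unbounded, then \(\rho^{-1}\in\mm\), and the sum lies in~\(\mm\).
  Both cases are impossible. Hence \(\alpha\ne0\) and \(\rho\in\BB\). As the~\(d_{v}\) are ordinary integers, this implies \(\beta\in\BB^{b}\), as claimed.

  We can now extend \(\operatorname{ev}_{\alpha}\) to~\(S[e]\) by sending \(e_{v}\) to the residue of~\(\beta_{v}\).
  This homomorphism annihilates all~\(f_{j}\).
  But some coordinate of~\(\alpha\) is a unit in~\(\OO\), and so is its \(N\)-th power.
  Thus one of the elements~\(t_{1}^{N}\),~\dots,~\(t_{r}^{N}\) is not annihilated, a contradiction.
\end{proof}

\begin{remark}
  It would not be enough to find a solution where some~\(t_{j}\) is non-zero in~\(\kk\).
  For a constant sequence~\(p_{i}=p\), the prime~\(p\) is invertible in~\(\kk\) while \(p^{N}=0\) for non-standard~\(N>0\).
  This is why we normalize \(\alpha\) first and bound \(\beta\) afterwards.
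\end{remark}

\subsection{The rank inequality}

\begin{theorem}
  \label{thm:sequence}
  Let \((q_{i})\) be a sequence of prime powers tending to infinity, and let \((\Z/q_{i})^{r}\) act freely on a finite-dimensional complex~\(X_{i}\).
  Assume that all~\(H^{*}(X_{i})\) are isomorphic, as ungraded groups, to the same finitely generated abelian group.
  If \(\mathcal A(X_{\bullet})\) has an elliptic model of type~\((a,b)\), then \(r\le a-b\).
\end{theorem}

\begin{proof}
  By Minkowski's theorem, the finite groups of automorphisms of a finitely generated abelian group have bounded order.
  Let \(c_{i}\) be the order of the image of~\((\Z/q_{i})^{r}\) in the automorphism group of~\(H^{*}(X_{i})\).
  For large~\(i\) the multiples of~\(c_{i}\) form a subgroup isomorphic to~\((\Z/q'_{i})^{r}\) with~\(q'_{i}=q_{i}/c_{i}\), and it acts trivially in cohomology.
  The~\(q'_{i}\) still tend to infinity, and \(\kk\) only depends on the primes~\(p_{i}\).
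  So we can assume that Proposition~\ref{thm:borel-model} applies.

  Let \(\pi\colon S\otimes\Lambda W\to S[e]\) be the algebra map that sets the odd generators~\(y_{j}\) equal to~\(0\), and let \(f_{j}=\pi(Dy_{j})\).
  The reduction of~\(f_{j}\) modulo~\(S^{+}\) is the polynomial~\(\bar f_{j}\) from Section~\ref{sec:elliptic}.
  We have \(\pi(De_{v})=0\) because \(S[e]\) is evenly graded.
  Since \(D\) is an \(S\)-linear derivation, it follows that \(\pi\) maps all coboundaries into the ideal~\((f_{1},\dots,f_{a})\).
  Hence this ideal contains \(t_{1}^{N}\),~\dots,~\(t_{r}^{N}\), and we conclude by Proposition~\ref{thm:krull}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main-2} and~\ref{thm:main-3}]
  If Theorem~\ref{thm:main-2} fails for some~\(k\), then there is a sequence of counterexamples~\(X_{i}\) with~\(m_{i}\to\infty\).
  We can assume that \(k_{o}\) is the same for all of them.
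  The largest prime power~\(q_{i}\) dividing~\(m_{i}\) tends to infinity, and \((\Z/q_{i})^{k_{o}+1}\) acts freely on~\(X_{i}\).
  By Lemma~\ref{thm:models}\,\ref{thm:models-1} and Theorem~\ref{thm:sequence} we get \(k_{o}+1\le k-(k-k_{o})\), which is absurd.

  Theorem~\ref{thm:main-3} follows in the same way from Lemma~\ref{thm:models}\,\ref{thm:models-2}.
\end{proof}

\begin{corollary}
  \label{thm:homogeneous}
  Let \(G\) be a compact simply connected Lie group and \(H\) a closed connected subgroup.
  The largest~\(r\) such that \((\Z/m)^{r}\) acts freely on~\(G/H\) for infinitely many~\(m\) is \(\rank G-\rank H\),
  where ``rank'' denotes the dimension of a maximal torus.
\end{corollary}

\begin{proof}
  The upper bound is Theorem~\ref{thm:main-3} combined with the long exact homotopy sequence.
  For the converse, choose maximal tori~\(T_{H}\subset T\) of~\(H\) and~\(G\).
  An element of~\(T\) has a fixed point in~\(G/H\) only if it lies in a Weyl conjugate of~\(T_{H}\).
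  A generic subtorus of~\(T\) of dimension~\(\rank G-\rank H\) contains only finitely many such elements.
  Its \(m\)-torsion subgroup acts freely whenever \(m\) is prime to their orders.
\end{proof}

\section{Solvable groups}
\label{sec:solvable}

In this section \(X\) is a cohomology product of \(k\)~spheres, \(k_{o}\) of them of odd dimension.
We write \(d(P)\) for the minimal number of generators of a group~\(P\).

\subsection{Background on \texorpdfstring{\(p\)}{p}-groups}

A finite \(p\)-group~\(Q\) is \emph{powerful} if \([Q,Q]\subset Q^{p}\), or \([Q,Q]\subset Q^{4}\) in the case~\(p=2\).
We need the following facts.
\begin{enumerate}[label=(P\arabic*),leftmargin=0.45in]
\item
  \label{P1}
  If every abelian normal subgroup of a finite \(p\)-group is generated by \(n\)~elements,
  then the number of generators of any subgroup is bounded by a function of~\(n\) alone.
  This is due to Thompson for odd~\(p\), see~\cite[Satz~III.12.3]{Huppert}; for~\(p=2\) see~\cite{Mann}.
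\item
  \label{P2}
  If all subgroups of a finite \(p\)-group are generated by \(n\)~elements,
  then it has a powerful subgroup whose index is bounded in terms of~\(n\) and~\(p\) \cite[Thm.~2.13]{DDMS}.
\item
  \label{P3}
  Let \(Q\) be powerful. The \(p^{j}\)-th powers form a powerful subgroup~\(Q_{j}\) with Frattini subgroup~\(Q_{j+1}\).
  The group~\(Q\) is a product of \(d(Q)\) cyclic subgroups, and \(d(H)\le d(Q)\) for all subgroups~\(H\)
  \cite[Thm.~2.7, Cor.~2.8, Thm.~2.9]{DDMS}.
\item
  \label{P4}
  Let \(Q\) be powerful. The number of elements of order at most~\(p^{n}\) is equal to~\([Q:Q_{n}]\),
  and they generate a subgroup of exponent at most~\(p^{n+1}\) \cite{FernandezAlcober}.
\end{enumerate}

\begin{lemma}
  \label{thm:bounded-rank}
  There is a constant~\(s(k)\) such that \(d(P)\le s(k)\) for every prime~\(p\) and every \(p\)-group~\(P\) acting freely on~\(X\).
\end{lemma}

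\begin{proof}
  By~\ref{P1} it suffices to bound the rank of an elementary abelian group~\(V\) acting freely.
  By Minkowski's theorem we may assume that \(V\) acts trivially on the free abelian group~\(H_{*}(X)\).
  Browder~\cite[Thm.~1.1]{Browder} has shown that \(|V|\) divides the product of the exponents of the groups~\(H^{j+1}(V;H_{j}(X))\) for~\(j\ge1\).
  Each exponent divides~\(p\), and fewer than~\(2^{k}\) of these groups are non-zero. Hence \(V\) has rank less than~\(2^{k}\).
\end{proof}

\subsection{Subgroups of small rank}

\begin{proposition}
  \label{thm:p-groups}
  Any \(p\)-group~\(P\) acting freely on~\(X\) has a powerful subgroup~\(P'\) with~\(d(P')\le k_{o}\)
  whose index is bounded in terms of~\(k\) and~\(p\). In particular, \(P'\) has rank at most~\(k_{o}\).
\end{proposition}

\begin{proof}
  In this proof, ``bounded'' means bounded in terms of~\(k\) and~\(p\).
  Write \(m=m(k)\) and~\(s=s(k)\), and let \(n\) be minimal with~\(p^{n}>m^{s}\).

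  An abelian subgroup~\(Z\subset P\) is a product of at most \(s\) cyclic groups.
  By Theorem~\ref{thm:main-2}, at most \(k_{o}\) of them have order~\(\ge m\). If the exponent of~\(Z\) divides~\(p^{n}\), we thus have
  \begin{equation}
    \label{eq:abelian}
    |Z|\le m^{s}\,p^{nk_{o}}<p^{n(k_{o}+1)}.
  \end{equation}

  By Lemma~\ref{thm:bounded-rank} and~\ref{P2}, there is a powerful subgroup~\(Q\subset P\) of bounded index.
  Let \(H\) be the normal subgroup of~\(Q\) generated by the elements of order at most~\(p^{n}\).
  Its exponent is bounded by~\ref{P4}. Applying \ref{P2} and~\ref{P3} to~\(H\), we see that its order is bounded, too.
  Hence there is a bounded~\(j\) such that \(Q_{j}\) centralizes~\(H\).

  The elements of order at most~\(p^{n}\) in~\(Q_{j}\) lie in~\(H\). They are therefore central in~\(Q_{j}\) and form an abelian subgroup~\(Z\).
  From~\ref{P4} and~\ref{P3} we get
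  \begin{equation}
    |Z|=[Q_{j}:Q_{j+n}]=p^{d(Q_{j})+\dots+d(Q_{j+n-1})}\ge p^{n\,d(Q_{j+n})}.
  \end{equation}
  Comparison with~\eqref{eq:abelian} shows that \(P'=Q_{j+n}\) is generated by \(k_{o}\)~elements.
  Its index in~\(Q\) is at most~\(p^{(j+n)s}\). The last claim follows from~\ref{P3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-1}]
  Let the finite solvable group~\(G\) act freely on~\(X\).
  By Theorem~\ref{thm:main-2}, it does not contain \((\Z/p)^{k_{o}+1}\) for any prime~\(p\ge m(k)\).

  Now let \(p<m(k)\). Let \(\bar G\) be the quotient of~\(G\) by its largest normal subgroup of order prime to~\(p\),
  and let \(P\) be the largest normal \(p\)-subgroup of~\(\bar G\).
  Then \(P\) is isomorphic to a subgroup of~\(G\), hence acts freely on~\(X\).
  Since \(G\) is solvable, \(\bar G/P\) acts faithfully on the Frattini quotient of~\(P\) \cite[Lemma~1.2.5]{HallHigman}.
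  By Lemma~\ref{thm:bounded-rank} the index of~\(P\) in~\(\bar G\) is thus at most the order of~\(GL_{s(k)}(\F_{p})\).

  Let \(G(p)\subset G\) be the inverse image of the subgroup~\(P'\subset P\) from Proposition~\ref{thm:p-groups}.
  Its index is bounded in terms of~\(k\) and~\(p\), and its Sylow \(p\)-subgroups are isomorphic to~\(P'\).
  The intersection of the groups~\(G(p)\) over all primes~\(p<m(k)\) has rank at most~\(k_{o}\), and its index is bounded in terms of~\(k\).
\end{proof}

\begin{remark}
  \label{rem:small-p}
  Our method needs the identity~\eqref{eq:q-zero}.
  For a constant sequence~\(q_{i}=p\) the limit of~\(BG\) has the cohomology of a point, and no information is left.

  What remains of the conjecture can be phrased as a question about the constant.
  Let \(C_{p}(k)\) be the optimal constant in Theorem~\ref{thm:main-1} for \(p\)-groups.
  If \((\Z/p)^{r}\) acts freely on~\(X\) with~\(r>k_{o}\), then the product action on~\(X^{n}\) shows \(C_{p}(nk)\ge p^{n}\).
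  For an odd prime~\(p\), the expected bound~\(r\le k_{o}\) for all cohomology products of spheres
  is therefore equivalent to \(C_{p}(k)\) growing subexponentially in~\(k\).
  We have shown that \(C_{p}(k)\) is finite.
\end{remark}

\end{document}
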